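\documentclass[12pt,reqno]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\bh}{\mathbf h}
\newcommand{\bsh}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

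\title[The third moment of quantum fluctuations]
{The third moment of quantum fluctuations of holomorphic Hecke eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the fluctuations of the mass of holomorphic Hecke eigenforms on the modular surface, whose variance was found by Luo and Sarnak, have asymptotically vanishing third moment. Over weights of size $K$ the normalized third moment is $O(K^{-1/2+\eps})$, and a power saving persists in windows of length $K^{7/8+\delta}$. It follows that fluctuations of the expected size occur with both signs, and that they do not correlate with central values of $\mathrm{GL}(3)\times\mathrm{GL}(2)$ $L$-functions.

The proof uses the Petersson formula for a product of three Hecke eigenvalues. Most of the oscillation of the Bessel function is a periodic cubic polynomial, which completes the phase of the Kloosterman sum to a $3\times3$ determinant. Poisson summation then gives square root cancellation at all but four frequencies. The leading terms at these four frequencies vanish.
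\end{abstract}
\maketitle

\section{Introduction}

Quantum unique ergodicity identifies the limit of the mass of eigenfunctions. A finer problem is to describe how the mass fluctuates about this limit. For generic chaotic systems, the heuristics of Feingold--Peres \cite{FP} and Eckhardt et al.\ \cite{EFK} predict the variance of the fluctuations and suggest a Gaussian law. In particular, the normalized third moment should tend to zero.

The basic arithmetic example is the family of holomorphic Hecke eigenforms of large weight $k$ on the modular surface. Their mass equidistributes, by Holowinsky--Soundararajan \cite{HoS}. Luo--Sarnak \cite{LS03,LS04} showed that the fluctuations have size $k^{-1/2}$ in mean square and computed their variance. The variance was later found for Maass forms by Zhao \cite{Zhao} and Sarnak--Zhao \cite{SZ}, and for compact quotients by Nelson \cite{NelsonQV}. For the quantum cat map, Kurlberg--Rudnick \cite{KR} also obtained a fourth moment. On the modular surface, Watson's formula \cite{Watson} relates the even moments to moments of $L$-functions; see Das--Khan \cite{DK} for a third moment bound for the $L$-values that arise from Eisenstein series. The odd moments depend on the signs of the periods, which Watson's formula does not determine. We know of no earlier result giving cancellation in the third moment for this family, even under the Riemann hypothesis.

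In this paper, we prove that the third moment vanishes in the limit, with a saving of $K^{1/2-\eps}$ over weights $k\asymp K$. The result holds for all smooth compactly supported observables of mean zero and for Maass cusp forms. It remains nontrivial in short windows of weights.

\subsection{Main result}

Let $\Gamma=\mathrm{PSL}_2(\Z)$ and $\dd\mu=y^{-2}\dd x\dd y$. For even $k$, let $H_k$ be the set of normalized Hecke eigenforms
\[
 f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}\e(nz),\qquad \lambda_f(1)=1,
\]
of weight $k$ for $\Gamma$. Put
\[
 \mu_f(\psi)=\frac1{\|f\|^2}\int_{\Gamma\backslash\HH}\psi(z)\,y^k|f(z)|^2\dd\mu,
 \qquad
 \|f\|^2=\int_{\Gamma\backslash\HH}y^k|f(z)|^2\dd\mu .
\]
By an \emph{observable} we mean a finite linear combination of Maass cusp forms and of functions in $C_c^\infty(\Gamma\backslash\HH)$ with mean zero. Throughout, $u$ is a smooth function supported in $[0,1]$.

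\begin{theorem}\label{thm:main}
Let $\psi_1,\psi_2,\psi_3$ be observables and let $\eps>0$. Uniformly for $K^{1/2}\le M\le K$,
\begin{equation}\label{eq:main}
 \sum_{k\ \mathrm{even}}u\!\left(\frac{k-K}M\right)
 \sum_{f\in H_k}L(1,\sym^2f)^2\,\mu_f(\psi_1)\mu_f(\psi_2)\mu_f(\psi_3)
 \ll K^\eps\left(\frac KM\right)^3 .
\end{equation}
The implied constant depends only on $\eps$, the $\psi_i$, and bounds for finitely many derivatives of $u$.
\end{theorem}

\begin{remark}
For $M=K$ there are about $K^2$ forms in the sum, and the bound is $K^\eps$. The Lindel\"of hypothesis gives $\mu_f(\phi)\ll k^{-1/2+\eps}$ for a Hecke--Maass cusp form $\phi$, and hence only the bound $K^{1/2+\eps}$.
\end{remark}

\begin{remark}
We prove an upper bound and not an asymptotic formula. The diagonal terms of the trace formula can be as large as the bound for $M=K$, up to the factor $K^\eps$; see Remark~\ref{rem:diag}. We therefore expect the exponent to be sharp in that case. We also do not remove the factor $L(1,\sym^2f)^2$. It corresponds to the normalization in \cite{LS04}, as we explain next.
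\end{remark}

\subsection{Applications}

Define the harmonic weight and the normalized fluctuation by
\[
 \omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\|f\|^2}
 =\frac{2\pi^2}{(k-1)L(1,\sym^2f)},
 \qquad
 Z_f(\psi)=k^{1/2}L(1,\sym^2f)\,\mu_f(\psi).
\]
Fix $u\ge0$, not identically zero. Let $\E_{K,M}$ be the expectation for the probability measure that gives $f\in H_k$ a mass proportional to $u((k-K)/M)\,\omega_f$. Let $\phi$ be a real-valued even Hecke--Maass cusp form. By Luo--Sarnak \cite[Theorem~1]{LS04}, the second moment $\E_{K,K}[Z_f(\phi)^2]$ tends to a positive multiple of $L(1/2,\phi)$. Theorem~\ref{thm:main} gives the next moment.

\begin{corollary}[Vanishing skewness]\label{cor:skew}
For every observable $\psi$, every $A>0$, and $K^{1/2}\le M\le K$,
\[
 \E_{K,M}[Z_f(\psi)]\ll K^{-A},
 \qquad
 \E_{K,M}[Z_f(\psi)^3]\ll K^{-1/2+\eps}\left(\frac KM\right)^4 .
\]
Thus the third moment tends to zero if $M\ge K^{7/8+\delta}$ for a fixed $\delta>0$.
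\end{corollary}

The first two moments leave open the possibility that all fluctuations of the expected size have the same sign. The third moment excludes this.

\begin{corollary}[Fluctuations of both signs]\label{cor:signs}
Suppose that $L(1/2,\phi)\ne0$. There is $c>0$ such that, for all large $K$, each of the inequalities
\[
 Z_f(\phi)>c,\qquad Z_f(\phi)<-c
\]
holds for $\gg K^{1/2-\eps}$ forms $f$ of weight $K\le k\le2K$.
\end{corollary}

By Watson's formula, we also obtain an estimate without harmonic weights.

\begin{corollary}[Central values and fluctuations]\label{cor:watson}
Suppose that $L(1/2,\phi)\ne0$, and let $\psi$ be an observable. For $K^{1/2}\le M\le K$,
\[
 \sum_{k\ \mathrm{even}}u\!\left(\frac{k-K}M\right)
 \sum_{f\in H_k}L(\tfrac12,\sym^2f\times\phi)\,\mu_f(\psi)
 \ll K^{1+\eps}\left(\frac KM\right)^3 .
\]
\end{corollary}

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}

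Take $M=K$ and omit smooth weights. Unfolding expresses $\mu_f(\psi)/\omega_f$ through the sums
\[
 \sum_{n\asymp K}\lambda_f\bigl(n(n+m)\bigr),
\]
where $m\ge1$ is small. Write $Q_i=n_i(n_i+m_i)$. The harmonic third moment of these sums, summed over $k$, has natural size $K^{5/2}$. We have to show that it is $O(K^{2+\eps})$.

The diagonal of the Petersson formula counts solutions of
\[
 Q_1=w_2w_3,\qquad Q_2=w_1w_3,\qquad Q_3=w_1w_2.
\]
A gap principle shows that there are $O(K^{1+\eps})$ of them. After the sum over $k$, the main range of the Kloosterman term is
\[
 \frac1K\sum_{q\asymp K}\ \sum_{n_1,n_2,n_3\asymp K}
 S(Q_1,Q_2,Q_3;q)\,\e\!\left(\frac{2\sqrt{Q_1Q_2Q_3}}q\right),
\]
where $S$ is the Kloosterman sum with three arguments in \eqref{eq:S3}. Weil's bound gives only $K^{7/2+\eps}$.

The phase has size $K^2$. However, $2\sqrt{Q_1Q_2Q_3}$ differs by $O(K)$ from the integral polynomial
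\[
 P(\bn)=n_1n_2n_3+(n_1+m_1)(n_2+m_2)(n_3+m_3).
\]
We put the periodic factor $\e(P(\bn)/q)$ into the arithmetic sum, and what remains does not oscillate. Moving a periodic cubic factor into the complete sum before Poisson summation is a technique of Huang--S\"odergren \cite{HS}. A quadratic factor is treated in this way in \cite{LS04}; see also Conrey--Iwaniec \cite{CI}.

Poisson summation in $\bn$ now leaves $O(K^\eps)$ frequencies $\bh$, with complete sums
\[
 \mathfrak S(\bh;q)=\frac1q\sum_{\bn,\by\bmod q}\e_q(\det U+\bh\cdot\bn),
\]
where
\begin{equation}\label{eq:U}
 U=\begin{pmatrix}
 -y_1&n_3&n_2+m_2\\
 n_3+m_3&-y_2&n_1\\
 n_2&n_1+m_1&-y_3
 \end{pmatrix}.
\end{equation}
Sums with a cubic norm form in the phase also occur in the work of Mao--Rallis \cite{MR}. Here Gauss sums reduce $\mathfrak S(\bh;q)$ to a Sali\'e sum. Its generic size is $q^2$, which gives the required bound $K^{2+\eps}$.

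For four frequencies the complete sum is positive and of size $q^3$. Each of these could contribute $K^3$. After the sum over $q$ is replaced by an integral, the leading term is a multiple of
\[
 \int_\R G(t)\int_0^\infty\frac{\sin(\xi c(t))}{\xi}\dd\xi\dd t,
\]
where $G$ is the cosine transform of the weight in $k$. The inequality of arithmetic and geometric means shows that $c(t)>0$ for almost all $t$. The inner integral is then the constant $\pi/2$, and $G$ has integral zero.

\subsection*{Organization and notation}

Section~\ref{sec:prelim} reduces the fluctuations to sums of Hecke eigenvalues and records the trace formula. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof} and the corollaries in Section~\ref{sec:applications}.

We put $\e(x)=e^{2\pi ix}$ and $\e_q(x)=\e(x/q)$, and $\tau$ is the divisor function. A bar denotes a modular inverse. The parameter $K$ is large, and
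\[
 R=K/M.
\]
A quantity is \emph{negligible} if it is $O_A(K^{-A})$ for every $A$. In estimates, $K^\eps$ stands for $K^{c\eps}$ with an absolute constant $c$ that may change from line to line. When the indices $i,j,l$ occur together, they are $1,2,3$ in some order.

\section{Preliminaries}\label{sec:prelim}

\subsection{Poincar\'e series with nonzero index}

For $m\in\Z$ and a function $v$ on $(0,\infty)$, let
\[
 \mathcal P_m(z;v)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}
 v(\Im\gamma z)\,\e(m\Re\gamma z).
\]
The index $m=0$ can be avoided, even for observables that are not cuspidal.

\begin{lemma}\label{lem:poincare}
Every observable can be written as $\psi=\sum_{m\ne0}\mathcal P_m(\,\cdot\,;v_m)$, where for all $j,A\ge0$,
\begin{equation}\label{eq:vm}
 (y\partial_y)^jv_m(y)\ll_{j,A}(|m|+y+y^{-1})^{-A}.
\end{equation}
\end{lemma}
\begin{proof}
First let $\psi\in C_c^\infty(\Gamma\backslash\HH)$ have mean zero. Choose $\Psi\in C_c^\infty(\HH)$ with $\psi=\sum_{\gamma\in\Gamma}\Psi\circ\gamma$. Then $\int_\HH\Psi\dd\mu=0$, so $\Psi y^{-2}\dd x\wedge\dd y=\dd\alpha$ for a smooth compactly supported one-form $\alpha$ on $\HH$. Let
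\[
 \gamma_0z=z,\qquad \gamma_1z=-1/z,\qquad \gamma_2z=-1/(z+1).
\]
The derivative $\partial_x\Im\gamma_1z$ vanishes only when $x=0$, and $\partial_x\Im\gamma_2z$ only when $x=-1$. Hence the three forms $\gamma_j^*\dd y$ span the cotangent space at each point. A partition of unity gives
\[
 \alpha=\sum_{j=0}^2\gamma_j^*(a_j\dd y),\qquad a_j\in C_c^\infty(\HH).
\]
Put $a=a_0+a_1+a_2$. The forms $\alpha$ and $a\dd y$ have the same sum over $\Gamma$. Taking exterior derivatives, we get
\[
 \psi=\sum_{\gamma\in\Gamma}(y^2\partial_xa)\circ\gamma .
\]
Poisson summation over $\Gamma_\infty$ gives the expansion with
\[
 v_m(y)=y^2\int_\R\partial_xa(x+iy)\,\e(-mx)\dd x.
\]
These functions satisfy \eqref{eq:vm}, and $v_0=0$.

For a Maass cusp form we use an unfolding as in Nelson \cite{NelsonEval}. The function $(2\pi|v|^2-1)e^{-\pi|v|^2}$ on $\R^2$ is the negative of its Fourier transform, and a planar lattice of covolume one is a rotation of its dual. So this function has sum zero over the lattice $y^{-1/2}(\Z z+\Z)$. Separating the zero vector gives
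\[
 1=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\theta(\Im\gamma z),
 \qquad
 \theta(y)=2\sum_{d\ge1}\left(\frac{2\pi d^2}y-1\right)e^{-\pi d^2/y}.
\]
If $\psi(z)=\sqrt y\sum_{m\ne0}c(m)K_{it}(2\pi|m|y)\e(mx)$, we may therefore take
\[
 v_m(y)=c(m)\theta(y)\sqrt y\,K_{it}(2\pi|m|y).
\]
The coefficients $c(m)$ grow at most polynomially, and $\theta$ decays exponentially in $1/y$ as $y\to0$. Together with the decay of the Bessel function, this gives \eqref{eq:vm}.
\end{proof}

\subsection{Reduction to sums of Hecke eigenvalues}

The next calculation follows \cite{LS03}.

\begin{lemma}\label{lem:unfold}
Let $\psi$ be an observable. For $K\le k\le2K$ and $f\in H_k$, the quotient $\mu_f(\psi)/\omega_f$ is, up to a negligible error, a sum of $O(K^\eps)$ expressions
\[
 \sum_{n\ge1}\lambda_f\bigl(n(n+m)\bigr)V(n,k).
\]
Here $1\le m\le K^\eps$, and $V$ is smooth and independent of $f$. It is supported on $N\le x\le2N$ for some $K^{1-\eps}\le N\le K^{1+\eps}$, and $(x\partial_x)^a(k\partial_k)^bV(x,k)\ll_{a,b}1$.
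\end{lemma}
\begin{proof}
Let $\widetilde v_m(s)=\int_0^\infty v_m(y)y^{s-1}\dd y$. By \eqref{eq:vm}, this is entire and $O_A((|m|+|s|)^{-A})$ in vertical strips. Unfolding and Mellin inversion give
\[
 \mu_f\bigl(\mathcal P_m(\,\cdot\,;v_m)\bigr)
 =\omega_f\sum_{n\ge1}\lambda_f(n)\lambda_f(n+|m|)V_m(n,k),
\]
where
\[
 V_m(x,k)=\left(1-\frac{m^2}{(2x+|m|)^2}\right)^{\frac{k-1}2}
 \frac1{2\pi i}\int_{(0)}\widetilde v_m(s)\bigl(2\pi(2x+|m|)\bigr)^s
 \frac{\Gamma(k-1-s)}{\Gamma(k-1)}\dd s .
\]
On a fixed vertical line,
\[
 (k\partial_k)^b\frac{\Gamma(k-1-s)}{\Gamma(k-1)}\ll k^{-\Re s}(1+|s|)^b .
\]
Moving the contour in either direction, we may restrict to $|m|\le K^\eps$ and $K^{1-\eps}\le n\le K^{1+\eps}$. In this range $km^2/x^2$ is small, so all derivatives $(x\partial_x)^a(k\partial_k)^bV_m$ are bounded. It remains to insert a smooth dyadic partition of unity and the Hecke relation
\[
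 \lambda_f(n)\lambda_f(n+|m|)
 =\sum_{d\mid(n,m)}\lambda_f\!\left(\frac nd\left(\frac nd+\frac{|m|}d\right)\right).
 \qedhere
\]
\end{proof}

\subsection{The Petersson formula}

Let $S(a,b;c)$ be the classical Kloosterman sum. For even $k\ge4$, the Petersson formula \cite[Proposition~14.5]{IK} states that
\begin{equation}\label{eq:petersson}
 \sum_{f\in H_k}\omega_f\lambda_f(a)\lambda_f(b)
 =\delta_{a,b}+2\pi i^k\sum_{c\ge1}\frac{S(a,b;c)}c
 J_{k-1}\!\left(\frac{4\pi\sqrt{ab}}c\right).
\end{equation}
For three eigenvalues we use the real-valued sum
\begin{equation}\label{eq:S3}
 S(a_1,a_2,a_3;q)=\frac1q\sum_{\by\bmod q}\e_q(a_1y_1+a_2y_2+a_3y_3-y_1y_2y_3).
\end{equation}

\begin{lemma}\label{lem:triple}
Let $a_1,a_2,a_3\ge1$, and let $D(a_1,a_2,a_3)$ be the number of triples of positive integers $(w_1,w_2,w_3)$ with $a_i=w_jw_l$ for each $i$. Then
\begin{multline*}
 \sum_{f\in H_k}\omega_f\lambda_f(a_1)\lambda_f(a_2)\lambda_f(a_3)\\
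 =D(a_1,a_2,a_3)+2\pi i^k\sum_{q\ge1}\frac{S(a_1,a_2,a_3;q)}q
 J_{k-1}\!\left(\frac{4\pi\sqrt{a_1a_2a_3}}q\right).
\end{multline*}
\end{lemma}
\begin{proof}
Write $\lambda_f(a_1)\lambda_f(a_2)=\sum_{g\mid(a_1,a_2)}\lambda_f(a_1a_2/g^2)$ and apply \eqref{eq:petersson}. The diagonal gives $D$, with $w_3=g$. In the other term put $q=gc$. We then need the following form of the Selberg--Kuznetsov identity:
\[
 S(a_1,a_2,a_3;q)=\sum_{g\mid(a_1,a_2,q)}g\,S(a_1a_2/g^2,a_3;q/g).
\]
To check it, write $y_3=gd$ in \eqref{eq:S3}, where $g\mid q$ and $d$ is a unit modulo $c=q/g$. The sum over $y_1$ forces $g\mid a_1$ and $y_2\equiv\bar da_1/g\pmod c$. The sum over these $g$ values of $y_2$ vanishes unless $g\mid a_2$, and then equals $g\,\e_c(\bar da_1a_2/g^2)$. Summing over $d$ gives the identity.
\end{proof}

\subsection{An exponential sum over a quadric}

\begin{lemma}\label{lem:quadric}
Let $q$ be odd and $(a,q)=1$. For all integers $c_1,c_2,c_3$,
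\[
 \Bigg|\sum_{\substack{y_1,y_2,z\bmod q\\z^2-y_1y_2\equiv a}}
 \e_q(c_1y_1+c_2y_2+c_3z)\Bigg|\le\tau(q)\,q\,(c_1,c_2,c_3,q).
\]
\end{lemma}
\begin{proof}
By the Chinese remainder theorem, it is enough to prove the bound for $q=p^\nu$, with $2$ in place of $\tau(q)$. The quadric is smooth modulo $p$ and has $p^2+(\frac ap)p$ points. This settles the case in which $\nu=1$ and $p$ divides every $c_i$. If $\nu\ge2$ and $p$ divides every $c_i$, the sum is $p^2$ times a sum of the same kind modulo $p^{\nu-1}$, and we use induction.

Suppose that some $c_i$ is a unit. Detect the congruence by the characters $\e_q(b(z^2-y_1y_2-a))$. If $p\mid b$, shifting the corresponding variable by $q/p$ shows that the term vanishes. For the other $b$ we evaluate the Gauss sums. The absolute value of our sum becomes
\[
 q^{1/2}\,\Bigg|\ \sideset{}{^*}\sum_{b\bmod q}\left(\frac bq\right)
 \e_q\bigl(-ab-\overline{4b}\,(c_3^2-4c_1c_2)\bigr)\Bigg| .
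\]
Since $p\nmid a$, the classical evaluation of Sali\'e sums and of Kloosterman sums to prime power moduli \cite[\S12.3]{IK} bounds the last sum by $2q^{1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Applying the Petersson formula}

Fix integers $1\le m_i\le K^\eps$ and numbers $K^{1-\eps}\le N_i\le K^{1+\eps}$. Let $W(\bx,k)$ be a real-valued smooth function supported on $N_i\le x_i\le2N_i$ and $K\le k\le K+M$, such that
\begin{equation}\label{eq:W}
 (x_1\partial_{x_1})^{a_1}(x_2\partial_{x_2})^{a_2}(x_3\partial_{x_3})^{a_3}
 \partial_k^bW\ll M^{-b}
\end{equation}
for all fixed orders of differentiation. Write
\[
 Q_i(x)=x(x+m_i),\qquad Q(\bx)=Q_1(x_1)Q_2(x_2)Q_3(x_3),
\]
and abbreviate $Q_i(n_i)$ or $Q_i(x_i)$ to $Q_i$. Our goal is the bound
\begin{equation}\label{eq:goal}
 \mathcal M:=\sum_{k\ \mathrm{even}}\sum_{\bn\in\Z^3}W(\bn,k)
 \sum_{f\in H_k}\omega_f\lambda_f(Q_1)\lambda_f(Q_2)\lambda_f(Q_3)
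 \ll K^{1+\eps}MR^4 .
\end{equation}
By Lemma~\ref{lem:triple}, $\mathcal M=\mathcal D+\mathcal O$, where
\begin{align*}
 \mathcal D&=\sum_{k\ \mathrm{even}}\sum_{\bn}W(\bn,k)D(Q_1,Q_2,Q_3),\\
 \mathcal O&=2\pi\sum_{q\ge1}\sum_{\bn}\frac{S(Q_1,Q_2,Q_3;q)}q
 \sum_{k\ \mathrm{even}}i^kW(\bn,k)J_{k-1}\!\left(\frac{4\pi\sqrt{Q(\bn)}}q\right).
\end{align*}
For the diagonal we use a gap principle of the kind familiar from the theory of Diophantine triples; see \cite{Dujella}.

\begin{lemma}\label{lem:diag}
We have $\mathcal D\ll K^{1+\eps}M$.
\end{lemma}
\begin{proof}
Suppose that $Q_i=w_jw_l$ for each $i$. Since $w_i^2=Q_jQ_l/Q_i$, each $w_i$ lies between $K^{1-\eps}$ and $K^{1+\eps}$. Put $w=w_1w_2w_3$ and $a_i=m_i^2w_i$. From $(2n_i+m_i)^2=4w_jw_l+m_i^2$ we obtain
\[
 \prod_{i=1}^3(2n_i+m_i)=8w\prod_{i=1}^3\left(1+\frac{a_i}{4w}\right)^{1/2}
 =8w+a_1+a_2+a_3+O(K^{-1+\eps}).
\]
The error term is an integer, so it is zero. Squaring gives
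\[
 (a_1+a_2+a_3)^2-4(a_1a_2+a_1a_3+a_2a_3)=(m_1m_2m_3)^2 .
\]
Hence $w_1$ and $w_2$ leave at most two choices for $w_3$. There are $O(K^{1+\eps})$ choices for $n_3$, and then $O(K^\eps)$ factorizations $Q_3=w_1w_2$. Finally, the $w_i$ determine $n_1$ and $n_2$. Summing over $k$ proves the lemma.
\end{proof}

\begin{remark}\label{rem:diag}
If $m_3=m_1+m_2$, then every triple $\bn=(n,n+m_1,n)$ lies on the diagonal. So Lemma~\ref{lem:diag} is sharp up to $K^\eps$.
\end{remark}

\subsection{The averaged Bessel function}

The next lemma is a version of \cite[\S8]{ILS} for short windows.

\begin{lemma}\label{lem:bessel}
Let $g$ be real-valued, smooth and supported in $[K-1,K-1+M]$, with $g^{(b)}\ll_bM^{-b}$. Define
\begin{equation}\label{eq:B}
 G(t)=\int_\R g(y)\cos(2\pi ty)\dd y,
 \qquad
 B(\xi)=\frac i2\int_\R G(t)e^{-2i\xi\sin^2\pi t}\dd t .
\end{equation}
Then $G(t)\ll_AM(1+M|t|)^{-A}$ and $\int_\R G(t)\dd t=0$. For $\xi>0$,
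\begin{equation}\label{eq:besselsum}
 \sum_{k\ \mathrm{even}}i^kg(k-1)J_{k-1}(\xi)=2\Re\bigl(e^{i\xi}B(\xi)\bigr).
\end{equation}
The function $B(\xi)$ is negligible for $\xi\le K^{1-\eps}M$. For $1\le\xi\le K^5$ and fixed $b\ge0$,
\begin{equation}\label{eq:Bbound}
 \xi^bB^{(b)}(\xi)\ll K^\eps M\xi^{-1/2}\left(1+\frac{K^2}\xi\right)^b .
\end{equation}
\end{lemma}
\begin{proof}
The bound for $G$ follows by partial integration. By Fourier inversion, $\int G(t)\cos(2\pi ty)\dd t=g(y)/2$ for $y\ge0$. In particular $\int G=0$. Integrating the Jacobi--Anger expansion
\[
 \sin(\xi\cos2\pi t)=-2\sum_{\substack{k\ge2\\k\ \mathrm{even}}}
 i^kJ_{k-1}(\xi)\cos\bigl(2\pi(k-1)t\bigr)
\]
against $G$ gives \eqref{eq:besselsum}.

Let $\eta>0$ be small. Up to a negligible error, we may insert in $\xi^bB^{(b)}(\xi)$ a smooth cutoff $\chi(t)$ to $|t|\ll K^\eta/M$. We then open $G$ and integrate trivially over $y$, which costs a factor $M$. It remains to bound
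\[
 \int_\R\chi(t)(\xi\sin^2\pi t)^b
 \exp\bigl(\pm2\pi iyt-2i\xi\sin^2\pi t\bigr)\dd t,
 \qquad y\asymp K.
\]
If $\xi\le K^{1-2\eta}M$, the phase has derivative $\asymp K$. Each partial integration saves $K^\eta$, so the integral is negligible. Otherwise put $t_0=K^\eta(K/\xi+\xi^{-1/2})$. For $|t|\ge t_0$ the phase has derivative $\asymp\xi|t|$, and $\xi t^2\ge K^{2\eta}$. After a smooth dyadic partition, this range is negligible as well. On $|t|\ll t_0$, the second derivative test gives the bound $\xi^{-1/2}(\xi t_0^2)^b$. Choosing $\eta$ small in terms of $\eps$ and $b$ proves \eqref{eq:Bbound}.
\end{proof}

Let $G(\bx,t)$ and $B(\bx,\xi)$ be the functions \eqref{eq:B} for $g(y)=W(\bx,y+1)$, and put
\[
 F(\bx,q)=B\!\left(\bx,\frac{4\pi\sqrt{Q(\bx)}}q\right),
 \qquad
 \rho=\rho(q)=1+\frac qK .
\]
Then $F$ is negligible for $q>C_0$, where $C_0=K^{1+\eps}R$. We may restrict $\mathcal O$ to $q\le C_0$; for $q>K^{10}$ we use the bound $|J_{k-1}(\xi)|\le\xi^{k-1}$ instead of the lemma. Now let $q$ be real with $K^{-1}\le q\le C_0$. If $\mathfrak D$ is a product of $b$ of the operators $x_i\partial_{x_i}$ and $q\partial_q$, then \eqref{eq:Bbound} gives
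\begin{equation}\label{eq:Fbound}
 \mathfrak DF\ll K^\eps MK^{-3/2}q^{1/2}(K^\eps\rho)^b .
\end{equation}

\subsection{Applying Poisson summation}

Define
\[
 P(\bx)=x_1x_2x_3+(x_1+m_1)(x_2+m_2)(x_3+m_3),
 \qquad
 \Delta(\bx)=P(\bx)-2\sqrt{Q(\bx)} .
\]
We also use the centered variables $z_i=x_i+r_i$, where $r_i=m_i/2$. In these variables,
\begin{equation}\label{eq:centered}
 Q_i=z_i^2-r_i^2,\qquad P=2z_1z_2z_3+2(z_1r_2r_3+z_2r_1r_3+z_3r_1r_2).
\end{equation}
Expanding the square root gives
\begin{equation}\label{eq:Delta}
 \Delta(\bx)=z_1z_2z_3\left(\frac{r_1}{z_1}+\frac{r_2}{z_2}+\frac{r_3}{z_3}\right)^2
 +O(K^{-1+\eps}).
\end{equation}
The error term keeps its size under the operators $z_i\partial_{z_i}$. The main term is homogeneous of degree one in $\bz$. It is $O(K^{1+\eps})$, and remains so under the same operators.

The factor $e^{i\xi}$ in \eqref{eq:besselsum} equals $\e_q(P(\bn))\,\e(-\Delta(\bn)/q)$, and the first of these two factors has period $q$ in each $n_i$. For $\bh\in\Z^3$, put $\Delta_\bh(\bx)=\Delta(\bx)+\bh\cdot\bz$. Poisson summation in $\bn$ modulo $q$ gives, up to a negligible error,
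\begin{equation}\label{eq:poisson}
 \mathcal O=4\pi\Re\sum_{q\le C_0}\frac1{q^4}\sum_{\bh\in\Z^3}
 \e\!\left(\frac{\bh\cdot\bsh}{2q}\right)\mathfrak S(\bh;q)\,\mathcal J(\bh,q),
\end{equation}
where
\begin{align*}
 \mathfrak S(\bh;q)&=\sum_{\bn\bmod q}S(Q_1,Q_2,Q_3;q)\,\e_q\bigl(P(\bn)+\bh\cdot\bn\bigr),\\
 \mathcal J(\bh,q)&=\int_{\R^3}F(\bx,q)\,\e\!\left(-\frac{\Delta_\bh(\bx)}q\right)\dd\bx .
\end{align*}

\subsection{The integral transform}

\begin{lemma}\label{lem:integral}
Let $q$ be real with $K^{-1}\le q\le C_0$. There is $H=K^\eps\rho^2$ such that $\mathcal J(\bh,q)\ll_AK^{-A}|\bh|^{-4}$ for $|\bh|>H$. For every $\bh$,
\begin{equation}\label{eq:Jpoint}
 \mathcal J(\bh,q)\ll K^{1+\eps}Mq\rho^{-1/2},
 \qquad
 q\partial_q\mathcal J(\bh,q)\ll K^{1+\eps}Mq\rho^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:Jmean}
 \Bigg(\sum_{|\bh|\le H}|\mathcal J(\bh,q)|^2\Bigg)^{1/2}\ll K^{1+\eps}Mq\rho .
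\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:Fbound} and \eqref{eq:Delta}, each derivative of $F(\bx,q)\e(-\Delta(\bx)/q)$ in a variable $x_i$ costs a factor $K^\eps(\rho/K+1/q)\le K^\eps\rho^2/q$. Repeated partial integration proves the first assertion.

For $q\ge K$, the first bound in \eqref{eq:Jpoint} is the trivial estimate. For $q\le K$, note that $P$ is linear in $x_1$, so that
\[
 \partial_{x_1}^2\Delta_\bh=\frac{m_1^2}2\,\frac{(Q_2Q_3)^{1/2}}{Q_1^{3/2}}\gg K^{-1-\eps}.
\]
We apply the second derivative test in $x_1$ and integrate trivially in $x_2$ and $x_3$. This gives
\[
 \mathcal J(\bh,q)\ll K^{2+\eps}(qK)^{1/2}MK^{-3/2}q^{1/2}=K^{1+\eps}Mq .
\]

Let $\mathcal E=\sum_iz_i\partial_{z_i}$. Differentiating under the integral and integrating by parts with respect to $\mathcal E$, we find that
\[
 q\partial_q\mathcal J(\bh,q)=\int_{\R^3}
 \left(q\partial_qF+\mathcal EF+3F+2\pi i\,\frac{\Delta_\bh-\mathcal E\Delta_\bh}q\,F\right)
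 \e\!\left(-\frac{\Delta_\bh}q\right)\dd\bx .
\]
By \eqref{eq:Delta} and homogeneity, $\Delta_\bh-\mathcal E\Delta_\bh$ is $O(K^{-1+\eps})$, and remains so under the operators $z_i\partial_{z_i}$. The new amplitude therefore satisfies \eqref{eq:Fbound} with an extra factor $K^\eps\rho$. The preceding argument now gives the second bound in \eqref{eq:Jpoint}.

For $q\le K$, \eqref{eq:Jmean} follows from \eqref{eq:Jpoint}. For $q\ge K$, periodize $F\,\e(-\Delta/q)$ modulo $q\Z^3$. At most $O(K^\eps)$ translates overlap at any point, so Parseval's identity gives
\[
 \sum_\bh|\mathcal J(\bh,q)|^2\ll K^\eps q^3\int_{\R^3}|F(\bx,q)|^2\dd\bx\ll K^\eps M^2q^4 .
\]
This is \eqref{eq:Jmean}.
\end{proof}

\subsection{Complete exponential sums}

For $\bh\in\Z^3$, define
\begin{equation}\label{eq:A}
\begin{gathered}
 A_1=h_1(h_1+m_2m_3),\qquad A_2=h_2(h_2+m_1m_3),\\
 A_3=m_3^2h_3-2h_1h_2-m_3(m_1h_1+m_2h_2).
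\end{gathered}
\end{equation}
We call $\bh$ \emph{degenerate} if $A_1=A_2=A_3=0$. There are four such frequencies:
\begin{equation}\label{eq:degenerate}
 \mathbf 0,\quad(0,-m_1m_3,-m_1m_2),\quad(-m_2m_3,0,-m_1m_2),\quad(-m_2m_3,-m_1m_3,0).
\end{equation}
For each of the last three, \eqref{eq:centered} shows that $P+\bh\cdot\bz$ is obtained from $P$ by changing the sign of one $r_i$. For example, the last frequency gives
\begin{equation}\label{eq:flip}
 P(\bx)+\bh\cdot\bz=x_1x_2(x_3+m_3)+(x_1+m_1)(x_2+m_2)x_3 .
\end{equation}
In all four cases, $P+\bh\cdot\bz$ is a sum of two positive numbers with product $Q$. Hence
\begin{equation}\label{eq:amgm}
 \Delta_\bh(\bx)\ge0\qquad\text{for degenerate }\bh .
\end{equation}

We factor every modulus as $q=q_0q_1$, where $q_0\mid(2m_1m_2m_3)^\infty$ and $q_1$ is coprime to $2m_1m_2m_3$. By Rankin's trick, $q_0$ takes $O(K^\eps)$ values for $q\le C_0$.

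\begin{proposition}\label{prop:complete}
For all $\bh\in\Z^3$ and $q\ge1$,
\begin{equation}\label{eq:complete}
 |\mathfrak S(\bh;q)|\le m_3^2\,\tau(q)\,q^2q_0\,(A_1,A_2,A_3,q_1).
\end{equation}
If $\bh$ is degenerate, then
\begin{equation}\label{eq:sigma}
 \e\!\left(\frac{\bh\cdot\bsh}{2q}\right)\mathfrak S(\bh;q)=q^3\sum_{d\mid q}\beta(d),
\end{equation}
where $\beta$ is real-valued and $\sum_{d\le C_0}|\beta(d)|\ll K^\eps$.
\end{proposition}
\begin{proof}
The matrix \eqref{eq:U} has determinant
\[
 \det U=y_1Q_1+y_2Q_2+y_3Q_3-y_1y_2y_3+P(\bn).
\]
For a unit $\gamma$ modulo $q$, put
\[
 \mathfrak S_\gamma(\bh;q)=\frac1q\sum_{\bn,\by\bmod q}
 \e_q\bigl(\gamma(\det U+\bh\cdot\bn)\bigr).
\]
Then $\mathfrak S=\mathfrak S_1$ by \eqref{eq:S3}. For coprime $c$ and $c'$, the Chinese remainder theorem gives
\begin{equation}\label{eq:crt}
 \mathfrak S(\bh;cc')=\mathfrak S_{\overline{c'}}(\bh;c)\,\mathfrak S_{\bar c}(\bh;c').
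\end{equation}
In $\mathfrak S_\gamma(\bh;q)$, the sum over $y_3$ cancels the factor $1/q$ and imposes
\begin{equation}\label{eq:constraint}
 y_1y_2\equiv n_3(n_3+m_3)\pmod q .
\end{equation}

\medskip\noindent
\emph{Case 1: arbitrary moduli.}
The congruence \eqref{eq:constraint} has at most $\tau(q)q^2$ solutions $(y_1,y_2,n_3)$. For each of them, the sum over $(n_1,n_2)$ is a Gauss sum with quadratic part
\[
 y_1n_1^2+(2n_3+m_3)n_1n_2+y_2n_2^2 .
\]
The Hessian matrix of this form has determinant $\equiv-m_3^2\pmod q$. Its kernel modulo $q$ is therefore annihilated by $m_3^2$ and has at most $m_3^4$ elements. Squaring the Gauss sum shows that it is at most $m_3^2q$ in absolute value. Thus
\begin{equation}\label{eq:bad}
 |\mathfrak S_\gamma(\bh;q)|\le m_3^2\,\tau(q)\,q^3 .
\end{equation}

\medskip\noindent
\emph{Case 2: moduli coprime to $2m_1m_2m_3$.}
We may now use the centered variables modulo $q$. Put $t_i=h_i/2+r_jr_l$. After the sum over $y_3$, the phase is $\gamma$ times
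\[
 y_1z_1^2+2z_3z_1z_2+y_2z_2^2+2(t_1z_1+t_2z_2+t_3z_3)
 -y_1r_1^2-y_2r_2^2-\tfrac12\bh\cdot\bsh .
\]
By \eqref{eq:constraint}, the quadratic form in $(z_1,z_2)$ has determinant $y_1y_2-z_3^2\equiv-r_3^2$. Its Gauss sum is therefore $q$. Completing the square, we find that the sum over $(z_1,z_2)$ of the terms involving these variables is
\[
 q\,\e_q\bigl(\gamma\,\bar r_3^{\,2}(y_2t_1^2-2z_3t_1t_2+y_1t_2^2)\bigr).
\]
The quantities \eqref{eq:A} satisfy
\[
 A_1=4(t_1^2-r_2^2r_3^2),\qquad A_2=4(t_2^2-r_1^2r_3^2),\qquad A_3=8(t_3r_3^2-t_1t_2).
\]
It follows that
\begin{equation}\label{eq:good}
 \mathfrak S_\gamma(\bh;q)=q\,\e_q(-\gamma\,\bar2\,\bh\cdot\bsh)
 \sum_{\substack{y_1,y_2,z_3\bmod q\\z_3^2-y_1y_2\equiv r_3^2}}
 \e_q\bigl(\gamma\,\bar m_3^{\,2}(A_2y_1+A_1y_2+A_3z_3)\bigr).
\end{equation}
By Lemma~\ref{lem:quadric}, this is at most $\tau(q)q^2(A_1,A_2,A_3,q)$ in absolute value. Together with \eqref{eq:crt} and \eqref{eq:bad}, this proves \eqref{eq:complete}.

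\medskip\noindent
\emph{Case 3: degenerate frequencies.}
Let $q$ be arbitrary and first take $\bh=\mathbf0$. The matrix $U$ runs over all matrices modulo $q$ with
\[
 (U_{32}-U_{23},\ U_{13}-U_{31},\ U_{21}-U_{12})=\bsh .
\]
For $g\in\SL_3(\Z)$, the substitution $U\mapsto gUg^{\mathsf T}$ preserves the determinant and replaces $\bsh$ by $(g^{\mathsf T})^{-1}\bsh$. Hence $\mathfrak S_\gamma(\mathbf0;q)$ depends on $\bsh\in\Z^3$ only through $m=\gcd(m_1,m_2,m_3)$. For $\bsh=(0,0,m)$ we have
\[
 \det U=y_1n_1^2+(2n_3+m)n_1n_2+y_2n_2^2+y_3\bigl(n_3(n_3+m)-y_1y_2\bigr).
\]
The substitution $(n_1,y_1,y_2,y_3)\mapsto(\bar\gamma n_1,\gamma y_1,\bar\gamma y_2,\bar\gamma y_3)$ multiplies this by $\bar\gamma$. So $\mathfrak S_\gamma(\mathbf0;q)$ is independent of $\gamma$. Taking $\gamma=-1$ and using \eqref{eq:crt}, we see that
\[
 \sigma(q)=q^{-3}\mathfrak S(\mathbf0;q)
\]
is real and multiplicative.

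For the other frequencies in \eqref{eq:degenerate}, use \eqref{eq:flip} and its analogues and shift one variable $n_i$ by $m_i$. The left side of \eqref{eq:sigma} becomes the sum $\mathfrak S(\mathbf0;q)$ with $m_i$ replaced by $-m_i$. It therefore equals $q^3\sigma(q)$ as well.

Write $\sigma(q)=\sum_{d\mid q}\beta(d)$. If $p\nmid2m_1m_2m_3$, counting the points of the quadric in \eqref{eq:good} gives $\sigma(p^\nu)=1+1/p$ for $\nu\ge1$. Thus $\beta(p)=1/p$ and $\beta(p^\nu)=0$ for $\nu\ge2$. Factor $d=d_0d_1$ in the same way as $q$. By \eqref{eq:bad},
\[
 |\beta(d)|\le m_3^2\,\tau(d_0)^2/d_1 .
\]
Summing over $d\le C_0$ completes the proof.
\end{proof}

\subsection{Estimate for the nondegenerate frequencies}

\begin{proposition}\label{prop:generic}
The nondegenerate frequencies contribute $O(K^{1+\eps}MR^4)$ to \eqref{eq:poisson}.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:integral} and \eqref{eq:complete}, their contribution is, up to a negligible error,
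\begin{equation}\label{eq:generic}
 \ll K^\eps\sum_{q\le C_0}\frac{q_0}{q^2}\sum_{d\mid q_1}d
 \sum_{\bh\in\mathcal H_d}|\mathcal J(\bh,q)|.
\end{equation}
Here $\mathcal H_d$ is the set of nondegenerate $\bh$ with $|\bh|\le H$ and $d\mid(A_1,A_2,A_3)$. Since some $A_i$ is nonzero, this set is empty unless $d\ll K^\eps H^2$.

Recall that $d$ is coprime to $m_1m_2m_3$. The conditions $d\mid A_1$ and $d\mid A_2$ leave at most $\tau(d)$ classes modulo $d$ for each of $h_1$ and $h_2$. The condition $d\mid A_3$ then determines $h_3$ modulo $d$. Hence
\[
 \#\mathcal H_d\ll K^\eps(1+H/d)^3 .
\]
If $d\le H$, then Cauchy--Schwarz and \eqref{eq:Jmean} give
\[
 d\sum_{\bh\in\mathcal H_d}|\mathcal J(\bh,q)|
 \ll K^{1+\eps}d\,(H/d)^{3/2}Mq\rho\ll K^{1+\eps}Mq\rho^4 .
\]
If $d>H$, then \eqref{eq:Jpoint} bounds the same expression by
\[
 K^{1+\eps}H^2Mq\rho^{-1/2}\ll K^{1+\eps}Mq\rho^{7/2}.
\]
Since $\rho\ll K^\eps R$, the sum \eqref{eq:generic} is
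\[
 \ll K^{1+\eps}MR^4\sum_{q\le C_0}\frac1{q_1}\ll K^{1+\eps}MR^4 .
 \qedhere
\]
\end{proof}

\subsection{Estimate for the degenerate frequencies}

\begin{proposition}\label{prop:degenerate}
The degenerate frequencies contribute $O(K^{1+\eps}MR^{1/2})$ to \eqref{eq:poisson}.
\end{proposition}
\begin{proof}
Fix a degenerate $\bh$, and put $I(q)=q^{-1}\Re\mathcal J(\bh,q)$ for real $q>0$. By \eqref{eq:sigma}, the contribution of $\bh$ is
\begin{equation}\label{eq:degsum}
 4\pi\sum_{d\le C_0}\beta(d)\sum_{1\le c\le C_0/d}I(cd).
\end{equation}
By \eqref{eq:Jpoint}, the supremum and the total variation of $I$ on $[K^{-1},C_0]$ are $O(K^{1+\eps}MR^{1/2})$. For $q>C_0$ we have $I(q)\ll_AK^{-A}/q$, and \eqref{eq:sine} below also gives $I(q)\ll K^{O(1)}/q^2$. The integral of $I$ over $q>C_0$ is thus negligible. Comparing the sum with an integral, we obtain
\begin{equation}\label{eq:euler}
 \sum_{1\le c\le C_0/d}I(cd)=\frac1d\int_{1/K}^\infty I(q)\dd q+O(K^{1+\eps}MR^{1/2}).
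\end{equation}

To estimate the integral, put
\[
 \xi=\frac{4\pi\sqrt{Q(\bx)}}q,
 \qquad
 \kappa(\bx,t)=\frac{\Delta_\bh(\bx)}{2\sqrt{Q(\bx)}}+2\sin^2\pi t .
\]
By \eqref{eq:amgm}, $\kappa(\bx,t)\ge2\sin^2\pi t$. Since $G$ is real, the definition \eqref{eq:B} gives
\begin{equation}\label{eq:sine}
 I(q)=\frac1{2q}\int_{\R^3}\int_\R G(\bx,t)\sin\bigl(\xi\kappa(\bx,t)\bigr)\dd t\dd\bx .
\end{equation}
Let $X=4\pi K\sqrt{Q(\bx)}$, so that $X\gg K^{4-\eps}$. Changing variables from $q$ to $\xi$, we get
\[
 \int_{1/K}^\infty I(q)\dd q
 =\frac12\int_{\R^3}\int_\R G(\bx,t)\int_0^X\frac{\sin(\xi\kappa(\bx,t))}\xi\dd\xi\dd t\dd\bx .
\]
The innermost integral equals
\[
 \frac\pi2+O\!\left(\frac1{1+X\sin^2\pi t}\right).
\]
The constant $\pi/2$ contributes nothing, because $\int_\R G(\bx,t)\dd t=0$. By the bound for $G$ in Lemma~\ref{lem:bessel}, the error term contributes $O(MX^{-1/2})$ to the $t$-integral. The variable $\bx$ ranges over a set of volume $O(K^{3+\eps})$, so
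\[
 \int_{1/K}^\infty I(q)\dd q\ll K^{1+\eps}M .
\]
We insert this into \eqref{eq:euler} and \eqref{eq:degsum}, and use the bound for $\beta$ in Proposition~\ref{prop:complete}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:diag} and Propositions~\ref{prop:generic} and~\ref{prop:degenerate} prove \eqref{eq:goal}. By the definition of $\omega_f$,
\[
 L(1,\sym^2f)^2\prod_{i=1}^3\mu_f(\psi_i)
 =\frac{4\pi^4}{(k-1)^2}\,\omega_f\prod_{i=1}^3\frac{\mu_f(\psi_i)}{\omega_f}.
\]
Apply Lemma~\ref{lem:unfold} to each factor. Up to a negligible error, the left side of \eqref{eq:main} becomes a sum of $O(K^\eps)$ terms $4\pi^4K^{-2}\mathcal M$, with
\[
 W(\bx,k)=u\!\left(\frac{k-K}M\right)\frac{K^2}{(k-1)^2}\prod_{i=1}^3V_i(x_i,k).
\]
The real and imaginary parts of $W$ satisfy \eqref{eq:W}. The total is therefore
\[
 \ll K^{-1+\eps}MR^4=K^\eps R^3 .
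 \qedhere
\]
\end{proof}

\section{Applications of Theorem~\ref{thm:main}}\label{sec:applications}

\subsection{Vanishing skewness}
\begin{proof}[Proof of Corollary~\ref{cor:skew}]
By \eqref{eq:petersson}, $\sum_{f\in H_k}\omega_f=1+o(1)$. The total mass that normalizes $\E_{K,M}$ is therefore $\asymp M$.

For the first moment, apply Lemma~\ref{lem:unfold} and then \eqref{eq:petersson} with $a=n(n+m)$ and $b=1$. There is no diagonal term. The argument of the Bessel function is $O(K^{1+\eps})$, so the Kloosterman term is negligible by Lemma~\ref{lem:bessel}.

For the third moment, note that
\begin{equation}\label{eq:Zcube}
 \omega_fZ_f(\psi)^3=\frac{2\pi^2k^{3/2}}{k-1}L(1,\sym^2f)^2\mu_f(\psi)^3 .
\end{equation}
We absorb the smooth factor $K^{-1/2}k^{3/2}/(k-1)$ into $u$. Theorem~\ref{thm:main} then gives
\[
 \E_{K,M}[Z_f(\psi)^3]\ll K^{1/2+\eps}M^{-1}R^3=K^{-1/2+\eps}R^4 .
 \qedhere
\]
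\end{proof}

\subsection{Fluctuations of both signs}
\begin{proof}[Proof of Corollary~\ref{cor:signs}]
Write $\E=\E_{K,K}$ and $Z=Z_f(\phi)$, and let $Z_+$ and $Z_-$ be the positive and negative parts of $Z$. By H\"older's inequality and the theorem of Luo--Sarnak,
\[
 \E[Z_+^3]+\E[Z_-^3]\ge\E[Z^2]^{3/2}\gg1 .
\]
Corollary~\ref{cor:skew} gives $\E[Z_+^3]-\E[Z_-^3]=o(1)$. Hence there is $c>0$ such that $\E[Z_\pm^3]\ge2c^3$ for both signs and all large $K$. The forms with $Z_\pm>c$ contribute at least $c^3$ to this expectation. On the other hand, $\mu_f(\phi)\ll1$ and $L(1,\sym^2f)\ll K^\eps$. By \eqref{eq:Zcube}, a single form contributes $O(K^{-1/2+\eps})$. The corollary follows.
\end{proof}

\subsection{Central values and fluctuations}
\begin{proof}[Proof of Corollary~\ref{cor:watson}]
Let $1/4+t_\phi^2$ be the Laplace eigenvalue of $\phi$. Watson's formula \cite{Watson} gives
\[
 L(1,\sym^2f)^2\mu_f(\phi)^2
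 =c_\phi\,\frac{|\Gamma(k-\frac12+it_\phi)|^2}{\Gamma(k)^2}\,
 L(\tfrac12,\phi)L(\tfrac12,\sym^2f\times\phi),
\]
where $c_\phi>0$ depends only on $\phi$. By Stirling's formula, the function
\[
 k\longmapsto\frac{\Gamma(k)^2}{K\,|\Gamma(k-\frac12+it_\phi)|^2}
\]
has $b$th derivative $O_b(K^{-b})$ on $[K,2K]$. We absorb it into $u$ and apply Theorem~\ref{thm:main} with $\psi_1=\psi_2=\phi$ and $\psi_3=\psi$.
\end{proof}

\end{document}
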